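\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{defn}{Definition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]

\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title{Simple closed geodesics of equal length on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We prove that a hyperbolic or negatively curved surface, orientable or not, has at most $C(\log L)^n$ simple closed geodesics of length exactly $L$, where $n$ is the dimension of its space of measured laminations. On closed orientable surfaces of variable curvature this order of growth is attained.
\end{abstract}

\maketitle

\section{Introduction}

Every hyperbolic surface contains arbitrarily large families of closed geodesics of equal length \cite{Ran}. The known families come from trace identities and have many self-intersections, and it is an old problem to decide how many \emph{simple} closed geodesics can share a length. Write $\mult(L)$ for the number of simple closed geodesics of length exactly $L$. On the modular torus the inequality $\mult(L)\leq 6$ is the uniqueness conjecture for Markov numbers. Schmutz Schaller \cite{Sch} conjectured the same inequality on every once-punctured hyperbolic torus. McShane and Parlier \cite{MP} proved that $\mult(L)\leq1$ on a generic hyperbolic surface, and recorded the existence of an upper bound in any given topological type as an open question.

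Upper bounds on an individual surface are scarce. On a once-punctured torus, length extends to a strictly convex norm on homology \cite{MR}, and Doan, Li and Nguyen \cite{DLN} recently obtained $\mult(L)=O((\log L)^2)$. Multiplicities on the surfaces $X(n)$ are studied in \cite{GMS}. In genus two and higher we know of no earlier bound, valid on every surface, that is smaller than a power of $L$.

In this paper we determine how fast $\mult(L)$ can grow on a closed orientable surface of negative curvature, and we prove the upper bound in every topological type. The method has two ingredients. The first is a stopping rule, which resembles the one in Norbury's proof \cite{Nor} of a McShane identity on non-orientable surfaces, which builds on \cite{McS,MirSim}. There one travels along a geodesic until it is forced to stop, groups together the geodesics that stop in the same way, and measures each group by a probability, without passing to the orientable double cover. Our rule applies to the gaps between the strands of a simple closed geodesic. The probability attached to a stopped gap measures how far length is from being a linear function of train track weights. The second ingredient is the principle behind the determinant method of Bombieri and Pila \cite{BP}, that the lattice points on a very flat piece of a hypersurface lie in a hyperplane.

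Closed geodesics are primitive and unoriented, and they may be one-sided or two-sided. A \emph{surface} $\Sigma$ is connected and is of one of two kinds. Either it is closed, with a metric of negative curvature of class at least $C^4$, or it is hyperbolic of finite area, possibly with cusps and compact geodesic boundary. Boundary geodesics are not counted. If there are $p$ cusps and boundary components in all, put
\[ n=-3\chi(\Sigma)-p, \]
which is the dimension of the space of measured laminations.

We begin with the most familiar case.

\begin{theorem}\label{th:hyp}
On any closed orientable hyperbolic surface of genus $g$ there is a constant $C$ such that $\mult(L)\leq C(\log L)^{6g-6}$ for all $L\geq2$.
\end{theorem}

Neither orientability nor constant curvature is needed.

\begin{theorem}\label{th:main}
On any surface $\Sigma$ there is a constant $C$ such that
\begin{equation}\label{eq:main}
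\mult(L)\leq C(\log L)^n\quad\text{for all }L\geq2.
\end{equation}
\end{theorem}

For the hyperbolic once-punctured torus this is the bound of \cite{DLN}. The non-orientable case does not follow from the orientable one, since the double cover would double the exponent. Finite covers do give a consequence for non-simple geodesics.

\begin{cor}
For any surface $\Sigma$ and any $k$ there are constants $C$ and $N$ such that, for $L\geq 2$, at most $C(\log L)^N$ closed geodesics with at most $k$ self-intersections have length $L$.
\end{cor}

The next theorem shows that (\ref{eq:main}) cannot be improved.

\begin{theorem}\label{th:sharp}
Let $h_0$ be a smooth negatively curved metric on a closed orientable surface of genus $g$, and let $n=6g-6$.
\begin{itemize}
\item[(i)] For each finite $k\geq4$, every $C^k$ neighbourhood of $h_0$ contains a negatively curved $C^k$ metric with
\[ 0<\limsup_{L\to\infty}\frac{\mult(L)}{(\log L)^n}<\infty. \]
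\item[(ii)] For any function $\epsilon(L)\to0$, every $C^\infty$ neighbourhood of $h_0$ contains a smooth negatively curved metric with $\mult(L)\geq\epsilon(L)(\log L)^n$ for arbitrarily large $L$.
\end{itemize}
\end{theorem}

For negatively curved metrics the question of boundedness therefore has a negative answer, and the largest possible order of growth is $(\log L)^{6g-6}$. We do not decide whether $\mult(L)$ is bounded in constant curvature. Theorem~\ref{th:sharp} shows that an argument which is stable under smooth perturbation of the metric cannot prove this, or even lower the exponent in Theorem~\ref{th:hyp}.

Section~\ref{sec:gaps} proves Theorem~\ref{th:main} from two geometric estimates, which are established in Section~\ref{sec:length}. The count of stopped gaps is a relative form of the polynomial count of Birman and Series \cite{BS}. That length is nearly linear in train track weights, with corrections coming from saddle connections, goes back to Thurston \cite{ThuMin}. In the final section we vary the metric and prove Theorem~\ref{th:sharp}, using Dehn twists in the manner of \cite{MP}.

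\section{Gaps between simple geodesics}\label{sec:gaps}

The letters $c$ and $C$ denote positive constants that depend only on $\Sigma$ and may change from line to line. A quantity is \emph{bounded} if it is at most $C$.

We use standard facts about train tracks; see \cite[\S8.9]{ThuGeo} and \cite[Chapter 1]{PH}, and \cite{DN} for non-orientable surfaces. The simple closed geodesics lie in a compact part of $\Sigma$, and the geodesic laminations there form a compact space in the Hausdorff topology. Each lamination has arbitrarily thin neighbourhoods $N$ that are foliated by \emph{ties} nearly orthogonal to its leaves. Collapsing the ties gives a train track $\tau$. This construction uses neither orientability nor constant curvature. By compactness there are finitely many pairs $(N,\tau)$ with the following properties.
\begin{itemize}
\item[(a)] Every simple closed geodesic lies in some $N$, at distance at least $c$ from $\partial N$ and nearly orthogonal to the ties.
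\item[(b)] Train paths in $\tau$ lift to uniform quasi-geodesics in the universal cover.
\item[(c)] The measures carried by $\tau$ span a space of dimension at most $n$.
\end{itemize}
Fix one such pair, and call a simple closed geodesic \emph{admissible} if it lies in $N$ as in (a). It is enough to count admissible geodesics.

We regard $\tau$ as a graph. A \emph{weight} $w$ assigns a non-negative integer to each edge, subject to the switch conditions, and $|w|$ is the sum of these integers. Drawing that many strands over each edge gives an embedded multicurve in $N$, unique up to isotopy along the ties. We identify an admissible geodesic with its weight, so that $|w|\leq C\ell(w)$, where $\ell$ denotes length.

Paths are always compared in the universal cover. Two train paths through a common point have a \emph{shared segment}, the longest common subpath containing that point. We write $|p|$ for the number of edges of a path $p$. For a finite set $Z$ of admissible geodesics let $\theta(Z)$ be the largest acute angle at which two members cross, with $\theta(Z)=0$ if they are disjoint. The next two propositions are proved in Section~\ref{sec:length}.

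\begin{prop}\label{pr:depth}
There is a function $d\geq0$ on finite train paths, which is unchanged by reversal, does not decrease when a path is extended, and satisfies
\begin{equation}\label{eq:depth}
|d(pq)-d(p)-d(q)|\leq C,\qquad c|p|-C\leq d(p)\leq C|p|.
\end{equation}
If two admissible geodesics cross at an angle $\theta$ and have shared segment $p$ there, then
\[ c\,e^{-d(p)/2}\leq\theta\leq C\,e^{-d(p)/2}. \]
\end{prop}

We call $d(p)$ the \emph{depth} of $p$. Up to a bounded factor, $e^{-d(p)}$ is the probability that a geodesic leaving one end of $p$ in a random direction passes within distance $1$ of the other end.

\begin{prop}\label{pr:span}
Let $Z$ be a set of admissible geodesics of the same length $L\geq2$. If the weights of $Z'\subset Z$ have the same affine span as those of $Z$, then
\[ \theta(Z)\leq CL^{n+3}\,\theta(Z'). \]
\end{prop}

Now draw a non-zero weight $z$. Two strands that are neighbours on a tie bound a \emph{gap}, which continues until its two sides take different edges. If they never do, the gap is an annulus or a M\"obius strip. Otherwise it is a rectangle lying over the shared segment $x_0x_1\dots x_k$ of its sides, and we call its ends, over the vertices $x_0$ and $x_k$, its \emph{mouths}. Different mouths lie between different pairs of half-edges of $\tau$, so the number of mouths is bounded.

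Fix a real number $m$. Enter a gap at a mouth and travel along it, until one of two things happens.
\begin{itemize}\item[{\bf A}] You leave through the other mouth: stop.
\item[{\bf B}] The path travelled has depth greater than $m$: stop.
\end{itemize}
Do this from every mouth, and call the parts travelled \emph{open}. Precisely, if $d(x_0\dots x_j)\leq m$ then the gap is open over the vertex $x_j$ and over the following edge $x_jx_{j+1}$, and likewise starting from $x_k$.

\begin{defn}
The train track $\sigma_m(z)$ is obtained from the multicurve $z$ by collapsing, along the ties, all parts of gaps that are not open. We call it a \emph{track of depth $m$}.
\end{defn}

The track $\sigma=\sigma_m(z)$ is embedded in $N$ and projects to $\tau$, taking edges to edges. For $m<0$ it is the support of $z$ in $\tau$. We say that $\sigma$ \emph{carries} a weight on $\tau$ if that weight is the image of a weight on $\sigma$. A \emph{branch} of $\sigma$ is a maximal arc or circle whose interior vertices all have valence two.

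The number of branches is bounded, independently of $m$ and $z$. Indeed each cusp of $\sigma$ comes from a mouth, and only a gap that is open from end to end can increase the number of components, by at most one. So, apart from the lengths of their branches, these tracks have finitely many types as abstract graphs with switch conditions.

\subsection{Relations between stopped tracks}

Let two train paths of $\tau$ pass through a vertex or edge $x$. Apply the rule above to their shared segment, treating its finite ends as mouths. We say that the paths \emph{part near $x$} if the rule makes $x$ open.

\begin{lemma}
Let two bi-infinite train paths of $\sigma_m(z)$ pass over the same vertex or edge $x$ of $\tau$. They are distinct over $x$ if and only if their projections part near $x$.
\end{lemma}

\begin{proof}
We may assume $m\geq0$. Strands keep their order as they pass through a vertex. So if an open gap lies between two paths at a vertex, and the paths leave over the same edge of $\tau$, then both sides of the gap leave over that edge.

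If the paths are distinct over $x$, an open part of a gap lies between them. Follow this gap back to the mouth from which it was opened. It is open all the way, so it stays between the paths while they take the same edges, and they cannot take the same edge at the mouth. Thus their shared segment ends at or before the mouth. As $d$ is monotone, they part near $x$.

Conversely, suppose that $x$ is opened from an end $y$ of the shared segment. The paths leave $y$ over different edges, so some gap has a mouth at $y$ between them. By the first paragraph this gap follows the shared segment from $y$ to $x$. It is open all the way, and so it separates the paths over $x$.
\end{proof}

\begin{prop}\label{pr:tracks}
Let $\sigma$ be a track of depth $m$ and let $Z$ be a non-empty finite set of admissible geodesics.
\begin{itemize}
\item[(i)] If $\sigma$ carries $w\neq0$, then $\sigma_m(w)$ is the support of $w$ in $\sigma$. For $m'\geq m$, every weight carried by $\sigma_{m'}(w)$ is carried by $\sigma$.
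\item[(ii)] If $\sigma$ carries every member of $Z$, then $\theta(Z)\leq Ce^{-m}$.
\item[(iii)] There is a constant $c_0>0$ such that, if $\theta(Z)\leq c_0e^{-m}$ and $z$ is the sum of the members of $Z$, then $\sigma_m(z)$ carries every member of $Z$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The strands of $w$ are train paths both in $\sigma$ and in $\sigma_m(w)$. By the lemma, two of them are identified over $x$ in one of these tracks exactly when they are identified in the other. This proves the first statement. The second follows because $\sigma_{m'}(w)$ collapses onto $\sigma_m(w)$.

(ii) Two lifted geodesics that cross do so once, so they exchange sides along their shared segment $p$. Since $\sigma$ is embedded, the corresponding paths in $\sigma$ meet at a vertex. By the lemma, this vertex divides $p$ into two paths of depth greater than $m$. Hence $d(p)\geq 2m-C$, and Proposition~\ref{pr:depth} applies.

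(iii) Open the gaps of $z$ from their mouths, one vertex and the following edge at a time. At the start the track is the support of $z$, and it carries every member of $Z$. We check that each step preserves this.

Suppose that a gap $G$ is about to be opened at a switch $y$ of the current track. On the side from which it arrives, $G$ divides the edges at $y$ into a left and a right group. Let $a(w)$ be the total weight of $w$ on the left group. Let
\[ 0=b_0(w)\leq b_1(w)\leq\dots\leq b_s(w) \]
be the partial sums, taken from the left, of its weights on the other side of $y$. The course of $G$ is determined by a relation
\[ a(z)=b_j(z)\quad\text{or}\quad b_j(z)<a(z)<b_{j+1}(z). \]
A member $w$ is carried after the step if it satisfies the same equality, or the same inequalities weakly.

Suppose that some member does not. Since $z$ is the sum of the members, there are $w,w'\in Z$ and $0<i<s$ with $a(w)>b_i(w)$ and $a(w')<b_i(w')$. Then $w$ has a strand passing from the left of $G$ to the right of the $i$th cusp on the other side of $y$, and $w'$ has a strand passing from the right of $G$ to the left of that cusp. The cusp either separates two edges of $\tau$, or is the end of the open part of a gap $G'$.

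As in the proof of the lemma, the shared segment $p$ of the two strands ends no later than the mouth of $G$ in one direction. In the other direction it ends at $y$, or no later than the mouth of $G'$. So $d(p)\leq2m+C$. The strands exchange sides along $p$, so the geodesics $w$ and $w'$ cross there, at an angle at least $ce^{-m}$. For small $c_0$ this is a contradiction.
\end{proof}

We now count the ways in which the gaps can stop when the depth is increased by $R\geq1$. Their number is not bounded, because a gap may wind many times around a short curve. We compensate by measuring a track by the number of short multicurves that it carries:
\[ W(\sigma)=\#\{u:\ u\text{ is a weight on $\tau$ carried by $\sigma$, and }|u|\leq R\}. \]
The zero weight is included, so by (c)
\begin{equation}\label{eq:W}
1\leq W(\sigma)\leq CR^n.
\end{equation}
The following inequality takes the place of the statement that the probabilities of the different outcomes add up to one.

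\begin{prop}\label{pr:count}
Let $\sigma$ be a track of depth $m$. Then
\begin{equation}\label{eq:count}
\sum_{\sigma'}W(\sigma')\leq C\,W(\sigma),
\end{equation}
where the sum is over the distinct tracks $\sigma'=\sigma_{m+R}(w)$ with $w$ carried by $\sigma$. The constant is independent of $\sigma$, $m$ and $R$.
\end{prop}

\begin{proof}
Write $|b|$ for the number of edges in a branch $b$ of $\sigma$.

Each $\sigma'$ has a weight that is positive on every branch. There are finitely many types of track, so we can choose such a weight $u(\sigma')$ with bounded entries. Let us estimate its image on $\sigma$. By Proposition~\ref{pr:tracks}(i), $\sigma'$ is obtained from a subtrack of $\sigma$ by opening the gaps of $w$ from depth $m$ to depth $m+R$. By (\ref{eq:depth}) this opens at most $CR$ further edges from each mouth. Hence at most $1+k_e$ edges of $\sigma'$ lie over an edge $e$ of $\sigma$, where $\sum_ek_e\leq CR$. The image of $u(\sigma')$ is constant along each branch $b$, and $b$ has an edge with $k_e\leq CR/|b|$. So its value on $b$ is at most $C(1+R/|b|)$.

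Let $u'$ be carried by $\sigma'$, with $|u'|\leq R$. Its value on $b$ is at most $R/|b|$. Thus $u=u(\sigma')+u'$ is the image of a weight on $\sigma$ that satisfies
\begin{equation}\label{eq:box}
u_b\leq C(1+R/|b|)\quad\text{for every branch }b.
\end{equation}
It is also carried by $\sigma'$ with positive weights, so $\sigma_{m+R}(u)=\sigma'$ by Proposition~\ref{pr:tracks}(i). Therefore $u$ determines $\sigma'$, and then $u'$. It follows that the left side of (\ref{eq:count}) is at most the number of weights on $\tau$ that are images of solutions of (\ref{eq:box}).

Again by finiteness of types, the weights on $\sigma$ are the non-negative integer combinations of a bounded number $H$ of weights $h$ with bounded entries. Write a solution of (\ref{eq:box}) as $u=\sum_ht_hh$. If $b$ is the longest branch used by $h$, then $|h|\leq C|b|$, and so
\[ t_h\leq u_b\leq C(1+R/|h|). \]
Divide $t_h$ by $k_h=\lfloor R/(H|h|)\rfloor+1$ to get $t_h=q_hk_h+r_h$ with $0\leq r_h<k_h$. The quotients $q_h$ are bounded, and $|\sum_hr_hh|\leq R$. So these weights lie in a bounded number of translates of the set counted by $W(\sigma)$.
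\end{proof}

\subsection{Proofs}

Theorem~\ref{th:hyp} is a special case of Theorem~\ref{th:main}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that $L$ is large. Put $R=(n+4)\log L$. We prove the following statement by induction on $k$.
\begin{quote}
There is a constant $C_k$, independent of $L$, with this property. If $Z$ is a set of admissible geodesics of length $L$, whose weights have affine span of dimension at most $k$ and are carried by a track $\sigma$ of some depth $m$, then $\#Z\leq C_kW(\sigma)$.
\end{quote}
If $k=0$ then $\#Z\leq1$. If $\theta(Z)=0$ then the members of $Z$ are disjoint, and their number is bounded. So let $k\geq1$ and $\theta(Z)>0$, and assume that the span has dimension exactly $k$.

First we arrange that
\begin{equation}\label{eq:tight}
\theta(Z)\geq c_0e^{-m}.
\end{equation}
If this fails, define $m'>m$ by $\theta(Z)=c_0e^{-m'}$, and let $z$ be the sum of the members of $Z$. By Proposition~\ref{pr:tracks}(iii) the track $\sigma_{m'}(z)$ carries $Z$, and by Proposition~\ref{pr:tracks}(i) we have $W(\sigma_{m'}(z))\leq W(\sigma)$. Replace $\sigma$ and $m$ by $\sigma_{m'}(z)$ and $m'$.

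Now group the members $w$ of $Z$ according to the track $\sigma'=\sigma_{m+R}(w)$. A group $Z'$ is carried by its track $\sigma'$, so Proposition~\ref{pr:tracks}(ii) and (\ref{eq:tight}) give
\[ \theta(Z')\leq Ce^{-m-R}\leq CL^{-n-4}\,\theta(Z). \]
For large $L$, Proposition~\ref{pr:span} shows that the affine span of $Z'$ has dimension at most $k-1$. By induction and Proposition~\ref{pr:count},
\[ \#Z\leq C_{k-1}\sum_{\sigma'}W(\sigma')\leq C\,C_{k-1}W(\sigma). \]
This completes the induction.

Finally let $Z$ consist of all admissible geodesics of length $L$. Take $k=n$ and $m=-1$, and let $\sigma$ be the support in $\tau$ of the sum of $Z$. By (\ref{eq:W}) we get $\#Z\leq CR^n$. Adding over the finitely many pairs $(N,\tau)$ gives (\ref{eq:main}).
\end{proof}

\begin{proof}[Proof of the corollary]
The closed geodesics with at most $k$ self-intersections fall into finitely many mapping class group orbits. By a theorem of Scott \cite{Sco}, a representative of each orbit lifts to a simple closed curve in some finite cover. So there is a number $D$ such that each of these geodesics lifts, with the same length, to a simple closed geodesic in a cover of degree at most $D$. There are finitely many such covers, and Theorem~\ref{th:main} applies to each.
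\end{proof}

\section{Length estimates}\label{sec:length}

The punctured Klein bottle shows what to expect. Its one-sided simple closed geodesics form a sequence $\gamma_i$, and the numbers $y_i=\sinh\frac12\ell(\gamma_i)$ satisfy $y_{i-1}y_{i+1}=y_i^2+1$, as shown in \cite{Nor}. Thus
\[ \log y_{i-1}+\log y_{i+1}-2\log y_i=\log(1+y_i^{-2}). \]
The departure from linearity is exponentially small, but it is positive and its size is known. In this section we show that in general it is comparable to the square of a crossing angle, up to a power of the length. The curvature of $\Sigma$ is denoted by $K$.

\subsection{Depth and angle}

\begin{proof}[Proof of Proposition~\ref{pr:depth}]
For points $x,y$ of the universal cover, let $J(x,y)$ be the length at $y$ of the normal Jacobi field along $[x,y]$ that vanishes at $x$ with unit derivative. Put $d_0(x,y)=\log(1+J(x,y))$. This function is symmetric, because the Wronskian of two Jacobi fields is constant. When $K=-1$ it is the distance, up to a bounded error.

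Along $[x,y]$ the function $u=J'/J$ solves $u'+u^2+K=0$, and it lies between two positive constants after time $1$. Up to a bounded error, $d_0$ is the integral of $u$ from time $1$ onwards, so it is comparable to the distance when that is large. Two such solutions, along two geodesics, satisfy
\[ (u_1-u_2)'=-(u_1+u_2)(u_1-u_2)-(K_1-K_2), \]
and therefore $\int|u_1-u_2|\leq C+C\int|K_1-K_2|$ over any interval on which both are past time $1$. This has two consequences.
\begin{itemize}
\item If $y\in[x,z]$, then $d_0(x,z)=d_0(x,y)+d_0(y,z)+O(1)$. Here $K_1=K_2$.
\item Moving $x$ and $y$ a bounded distance changes $d_0(x,y)$ by $O(1)$. Here the two segments approach each other exponentially away from their ends, and $K$ is Lipschitz.
\end{itemize}
Define $d(p)$ to be the largest value of $d_0$ on the pair of endpoints of a subpath of $p$. By (b), $d(p)$ differs by a bounded amount from the value of $d_0$ on the endpoints of $p$, and (\ref{eq:depth}) holds.

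Let two admissible geodesics cross at $o$ with angle $\theta$ and shared segment $p$. Let $x$ and $y$ be the points of the first geodesic over the two ends of $p$. Just beyond the tie through $y$ the geodesics are separated by a part of $\partial N$. So by (a) the distance from $y$ to the second geodesic lies between $c$ and $C$.

If $y$ is within distance $1$ of $o$, it follows that $\theta\geq c$. Otherwise drop the perpendicular from $y$ to the second geodesic. The angle $\theta$ is the integral along this perpendicular of $1/J(o,\cdot)$ times the component of its velocity normal to the radial direction from $o$. This component is at most $1$, and it is close to $1$ for a definite distance from the foot. In either case $\theta$ is comparable to $e^{-d_0(o,y)}$.

In the same way $\theta$ is comparable to $e^{-d_0(o,x)}$. Multiplying, $\theta^2$ is comparable to $e^{-d(p)}$.
\end{proof}

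\subsection{Resolving crossings}

Let $\Gamma$ be a finite collection of admissible geodesics, with repetitions allowed, and let $\ell(\Gamma)$ be its total length. Order the points of $\Gamma$ along each tie, counted with multiplicity, and follow the point of a given rank from tie to tie. This cuts and rejoins $\Gamma$ into a union $\widehat\Gamma$ of closed piecewise geodesics, of the same total length, with corners only at crossings of $\Gamma$. A small perturbation of $\widehat\Gamma$ is the embedded multicurve whose weight is the sum of the weights of $\Gamma$.

Straighten each component of $\widehat\Gamma$ to a closed geodesic, possibly multiply covered. These geodesics have no transverse crossings. Their total length $\ell^*(\Gamma)$ depends only on the total weight of $\Gamma$.

\begin{prop}\label{pr:defect}
\begin{itemize}
\item[(i)] If two members of $\Gamma$ cross at an angle $\theta$, then $\ell(\Gamma)-\ell^*(\Gamma)\geq c\theta^2$.
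\item[(ii)] There is a constant $\kappa_0>0$ such that, if the sum $\kappa$ of the turning angles at the corners of $\widehat\Gamma$ is at most $\kappa_0$, then $\ell(\Gamma)-\ell^*(\Gamma)\leq C\kappa^2$.
\end{itemize}
\end{prop}

\begin{proof}
Lift a component of $\widehat\Gamma$, and use Fermi coordinates $dr^2+G(t,r)^2dt^2$ about its axis. By (b) the signed distance $r$ is bounded along the lift. In this range $G-1$ and $rG_r/G$ are both comparable to $r^2$. Let $\phi\in(-\pi,\pi]$ be the angle between the lift and the forward direction $\partial_t$. With respect to arc length $s$,
\[ r'=\sin\phi,\qquad t'=\frac{\cos\phi}{G},\qquad r''=\frac{G_r}{G}\cos^2\phi, \]
the last equation holding away from corners. The functions $r^2$, $\phi^2$ and $rr'$ are periodic, even if the component is one-sided. Integrating over one period of each component,
\begin{equation}\label{eq:energy}
\ell(\Gamma)-\ell^*(\Gamma)=\int_{\widehat\Gamma}\Big(1-\frac{\cos\phi}{G}\Big)ds\asymp\int_{\widehat\Gamma}(r^2+\phi^2)\,ds,
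\end{equation}
where $\asymp$ means that the ratio lies between $c$ and $C$.

(i) Take segments of a fixed small length on the two members, centred at the crossing point $o$. Both are covered by $\widehat\Gamma$. Suppose that each contains a point, not a corner, where $|r|+|\phi|\leq\delta$. Then two axes pass within $C\delta$ of $o$, with directions within $C\delta$ of the two members. If $\delta$ is a small enough multiple of $\theta$, these axes cross transversely, which is impossible. So $|r|+|\phi|\geq c\theta$ almost everywhere on one of the segments, and (\ref{eq:energy}) gives the result.

(ii) It is enough to treat one component. Put $E=\int(r^2+\sin^2\phi)\,ds$. Away from corners
\[ (rr')'=\sin^2\phi+\frac{rG_r}{G}\cos^2\phi\geq c(r^2+\sin^2\phi), \]
and the jumps of $rr'$ add up to at most $\kappa\max|r|$ in absolute value. Integrating over a period gives $E\leq C\kappa\max|r|$. The period is at least $c$, so $\max r^2\leq C\int(r^2+r'^2)\,ds=CE$. Hence $E\leq C\kappa^2$ and $|r|\leq C\kappa$.

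It follows that $r''=O(\kappa)$ away from corners. The jumps of $r'$ in a period add up to at most $\kappa$, so $\sin\phi=r'=O(\kappa)$ everywhere. For small $\kappa_0$ the function $\cos\phi$ cannot change sign, and it is positive because $t$ increases over a period. Thus $|\phi|\leq C|\sin\phi|$, and (\ref{eq:energy}) gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:span}]
Assume that $\theta(Z)>0$, and let $w,w'\in Z$ cross at this angle. Choose $v_0,\dots,v_k\in Z'$ whose weights form an affine basis of the common span, so that $k\leq n$. All these weights have integer entries of size $O(L)$. By Cramer's rule there are integers $M\geq1$ and $a_i$, of size $O(L^{n+1})$, with
\[ M(w+w')=\sum_ia_iv_i,\qquad 2M=\sum_ia_i. \]
Move the negative terms to the left, and read the two sides as collections of geodesics:
\[ \Gamma=Mw+Mw'+\sum_{a_i<0}|a_i|v_i,\qquad \Gamma'=\sum_{a_i>0}a_iv_i. \]
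They have the same total weight, so $\ell^*(\Gamma)=\ell^*(\Gamma')$. They also have the same number of members, each of length $L$, so $\ell(\Gamma)=\ell(\Gamma')$.

The geodesics $v_i$ have $O(L^2)$ crossing points, and $O(L^{n+1})$ strands of $\widehat{\Gamma'}$ pass through each. So the total turning of $\widehat{\Gamma'}$ is $\kappa\leq CL^{n+3}\theta(Z')$. If $\kappa>\kappa_0$ the conclusion is immediate. Otherwise Proposition~\ref{pr:defect} gives
\[ c\,\theta(Z)^2\leq\ell(\Gamma)-\ell^*(\Gamma)=\ell(\Gamma')-\ell^*(\Gamma')\leq C\kappa^2. \qedhere \]
\end{proof}

\section{The space of metrics}\label{sec:metrics}

In this section the surface is closed and orientable, and $n=6g-6$. All metrics lie in a small $C^2$ neighbourhood of $h_0$. The constants $c$, $C$ and $C_1$ are uniform over this neighbourhood.

We use three facts. First, there are between $cR^n$ and $CR^n$ simple closed geodesics of length at most $R$, for large $R$ \cite{Riv,MirGro}.

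Second, two distinct lifts of closed geodesics of length at most $R$ have no tangent lines within $e^{-C_1R}$ of each other, for large $R$. Otherwise they would stay very close for a time $4R$. The commutator of the corresponding deck transformations would then move a point by less than the injectivity radius, so it would be trivial, and the two axes would coincide.

Third, let $\alpha$ and $\beta$ be simple closed geodesics meeting $i\geq1$ times, and let $T_\alpha$ be a Dehn twist. For $t\geq2$,
\begin{equation}\label{eq:twist}
(t-2)\,i\,\ell(\alpha)-\ell(\beta)\leq\ell(T_\alpha^t\beta)\leq t\,i\,\ell(\alpha)+\ell(\beta).
\end{equation}
For the upper bound, insert $t$ copies of $\alpha$ into $\beta$ at each crossing. For the lower bound, note that the geodesics $\beta$ and $T_\alpha^t\beta$ are in minimal position. In this position they form a grid in an annulus about $\alpha$, and the grid contains $(t-2)i$ loops homotopic to $\alpha$ with no arc in common. Compare \cite[Appendix A]{FLP} and \cite{MP}.

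\subsection{Creating equal lengths}

\begin{prop}\label{pr:perturb}
For each integer $k\geq2$ there is a number $\omega_k>0$ with the following property. Let $h$ be a smooth metric in the interior of our neighbourhood, let $\mathcal F$ be a finite set of closed geodesics of $h$, and let $\eta>0$. For all sufficiently large $R$ there is a smooth metric $h'$ such that
\begin{itemize}
\item $\|h'-h\|_{C^k}<\eta$, and $h'=h$ near the geodesics of $\mathcal F$;
\item $h'$ has at least $cR^n$ simple closed geodesics of length exactly $L=e^{\omega_kR}$.
\end{itemize}
The constant $c$ does not depend on $k$, $h$, $\mathcal F$ or $\eta$.
\end{prop}

\begin{proof}
Take $R$ larger than the lengths in $\mathcal F$. Let $\alpha_1,\dots,\alpha_M$ be the simple closed geodesics of $h$ of length at most $R$ that are not in $\mathcal F$. Then $M\geq cR^n$ for large $R$. Put $\rho=e^{-2C_1R}$ and $\omega_k=2C_1(k+1)+1$.

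Fix a unit segment of a lift of $\alpha_j$. At most $CR^{n+1}$ unit segments of other lifts of the $\alpha_i$ and of $\mathcal F$ come near it. By the second fact, each passes within $2\rho$ of it only along a set of length at most $C\rho e^{C_1R}$. The total tends to zero as $R\to\infty$. So there is a point $x_j\in\alpha_j$ whose disc of radius $2\rho$ meets all these geodesics only in one diameter, which lies on $\alpha_j$.

Let $\varphi_j\geq0$ be a bump function of the distance from $x_j$, equal to $1$ on the disc of radius $\rho/2$ and supported in the open disc of radius $\rho$. The supports are disjoint. Put
\[ h_s=\exp\Big(2\sum_js_j\varphi_j\Big)h,\qquad |s_j|\leq s_0=\frac{R^4}{\rho L}. \]
Then $\|h_s-h\|_{C^k}$ is at most a constant, depending on $h$ and $k$, times $s_0\rho^{-k}=R^4e^{-R}$. For large $R$ this is less than $\eta$, and $h_s$ lies in our neighbourhood. Write $\ell_s$ for geodesic length in $h_s$.

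The normal derivative of $\varphi_j$ vanishes along $\alpha_j$, so $\alpha_j$ remains a geodesic. The difference $\ell_s(\alpha_j)-\ell_0(\alpha_j)$ has the sign of $s_j$, and has absolute value at least $c|s_j|\rho$.

Fix, once and for all, a finite set of simple closed curves that fills the surface. Choose from it a curve $\beta_j$ that meets $\alpha_j$, say $i_j$ times, so that $1\leq i_j\leq CR$. Put
\[ t_j=\Big\lfloor\frac{L}{i_j\ell_0(\alpha_j)}\Big\rfloor,\qquad\gamma_j=T_{\alpha_j}^{t_j}\beta_j. \]
The curve $\gamma_j$ is simple, $t_ji_j\geq L/(2R)$, and (\ref{eq:twist}) gives
\[ \ell_s(\gamma_j)-L=t_ji_j\big(\ell_s(\alpha_j)-\ell_0(\alpha_j)\big)+O(R^2). \]
When $s_j=\pm s_0$ the first term on the right has absolute value at least $cR^3$. So $\ell_s(\gamma_j)-L$ is positive on the face $s_j=s_0$ of the cube $[-s_0,s_0]^M$, and negative on the opposite face.

In particular the curves $\gamma_j$ are distinct, as we see by taking $s_i=s_0$ and $s_j=-s_0$. By the Poincar\'e--Miranda theorem, the $M$ continuous functions $\ell_s(\gamma_j)-L$ have a common zero $s$ in the cube. Take $h'=h_s$.
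\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
Apply Proposition~\ref{pr:perturb} repeatedly, starting from $h_0$. This produces metrics $h_1,h_2,\dots$ and lengths $L_1<L_2<\dots$ tending to infinity. At each step let $\mathcal F$ consist of all the geodesics of equal length created at the earlier steps, and choose the numbers $\eta$ to have a small sum.

For (i) use the same $k$ at every step. The metrics converge in $C^k$ to a negatively curved metric near $h_0$. A geodesic created at step $j$ has a neighbourhood untouched by any given later step. So the limit metric agrees with $h_j$ to first order along it, and it is a geodesic of the limit metric, of length $L_j$. Hence
\[ \mult(L_j)\geq c\,\omega_k^{-n}(\log L_j)^n. \]
The upper limit is therefore positive, and it is finite by Theorem~\ref{th:main}.

For (ii) use $k=k_0+j$ at step $j$, where $k_0\geq2$ is such that the given neighbourhood contains a $C^{k_0}$ ball about $h_0$. Take $R$ at that step so large that $\epsilon(L_j)\leq c\,\omega_{k_0+j}^{-n}$. The metrics converge in $C^\infty$, and the limit satisfies $\mult(L_j)\geq\epsilon(L_j)(\log L_j)^n$ for every $j$.
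\end{proof}

The proof uses about $(\log L)^n$ independent deformations of the metric at length $L$, whereas hyperbolic metrics admit only $n$. This is why it leaves the conjecture of Schmutz Schaller untouched.

\begin{thebibliography}{99}

\bibitem{BS} J. S. Birman and C. Series, \emph{Geodesics with bounded intersection number on surfaces are sparsely distributed}, Topology 24 (1985), 217--225.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.

\bibitem{DN} C. Danthony and A. Nogueira, \emph{Measured foliations on nonorientable surfaces}, Ann. Sci. \'Ecole Norm. Sup. 23 (1990), 469--494.

\bibitem{DLN} N. M. Doan, X. Li and V. Nguyen, \emph{McShane--Rivin norm balls and simple-length multiplicities}, preprint, 2026.

\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Thurston's work on surfaces}, Mathematical Notes 48, Princeton University Press, 2012.

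\bibitem{GMS} J. Gaster, D. Mart\'inez-Granado and C.-L. Simon, \emph{Simple length multiplicity on $X(n)$}, arXiv:2611.16078.

\bibitem{McS} G. McShane, \emph{Simple geodesics and a series constant over Teichm\"uller space}, Invent. Math. 132 (1998), 607--632.

\bibitem{MP} G. McShane and H. Parlier, \emph{Multiplicities of simple closed geodesics and hypersurfaces in Teichm\"uller space}, Geom. Topol. 12 (2008), 1883--1919.

\bibitem{MR} G. McShane and I. Rivin, \emph{A norm on homology of surfaces and counting simple geodesics}, Internat. Math. Res. Notices (1995), 61--69.

\bibitem{MirSim} M. Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007), 179--222.

\bibitem{MirGro} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008), 97--125.

\bibitem{Nor} P. Norbury, \emph{Lengths of geodesics on non-orientable hyperbolic surfaces}, Geom. Dedicata 134 (2008), 153--176.

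\bibitem{PH} R. C. Penner and J. L. Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Studies 125, Princeton University Press, 1992.

\bibitem{Ran} B. Randol, \emph{The length spectrum of a Riemann surface is always of unbounded multiplicity}, Proc. Amer. Math. Soc. 78 (1980), 455--456.

\bibitem{Riv} I. Rivin, \emph{Simple curves on surfaces}, Geom. Dedicata 87 (2001), 345--360.

\bibitem{Sch} P. Schmutz Schaller, \emph{Geometry of Riemann surfaces based on closed geodesics}, Bull. Amer. Math. Soc. 35 (1998), 193--214.

\bibitem{Sco} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978), 555--565; correction, ibid. 32 (1985), 217--220.

\bibitem{ThuGeo} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1979.

\bibitem{ThuMin} W. P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

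\end{thebibliography}

\end{document}
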